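\documentclass{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{mainresult}{Main result}

\newcommand{\set}[1]{\left\{ #1 \right\}}
\newcommand{\card}[1]{\left| #1 \right|}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\down}{{\downarrow}}

\title{Cliques, independent sets and all 2-SAT solutions\\ with delay $O(n^{\eps})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

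\begin{document}

\maketitle

\begin{abstract}
The cliques of a graph and, more generally, the models of a 2-CNF formula are among the simplest objects that one can ask to list. They can be generated in time $O(n)$ each, where $n$ is the number of vertices or variables. Constant time per solution has been reached on special instances, recently by Brenner and Fink [2026] for the ideals and the antichains of a poset. Can the linear bound be beaten by a polynomial factor on all instances?

We show that its exponent can be made arbitrarily small. For every $\eps>0$, we give a deterministic algorithm listing the models of any 2-CNF formula with worst-case delay $O(n^{\eps})$, with polynomial preprocessing and polynomial space. This covers the cliques and the independent sets of all graphs. The algorithm uses fast matrix multiplication. Under the combinatorial $k$-clique hypothesis, no combinatorial algorithm improves on the exponent $1$.
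\end{abstract}

\section{Introduction} \label{sec:intro}

This article deals with two basic enumeration problems: listing all \textit{cliques} of a graph and listing all \textit{models} of a 2-CNF formula. A clique is any set of pairwise adjacent vertices, maximal or not. By complementation, listing cliques amounts to listing independent sets. A 2-CNF formula is a conjunction of clauses with at most two literals, and a model is a satisfying assignment. The second problem contains the first one: write a clause $\neg x \vee \neg y$ for each non-edge $xy$. There may be exponentially many solutions, so an algorithm is measured by its \textit{delay}, the time it needs to turn a solution into the next one, after a polynomial preprocessing.

Formulas in 2-CNF form one of the four classes of Boolean constraints with polynomial delay in the dichotomy of Creignou and H\'ebrard~\cite{CrHe97}. In 1994, Feder~\cite{Fe94} listed their models with delay $O(\Delta)$, where $\Delta$ is the maximum number of clauses containing a given variable. With $n$ variables, this is $O(n)$. The bound for the independent sets of a general graph is also linear. For instance, the recent algorithm of Cardinal {\em et al.}~\cite{CaHeMuVe26}, which follows a Hamilton path of the independent set polytope, has amortized delay $O(n)$.

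Much better is known on restricted instances. Uno~\cite{Un15} obtained constant amortized delay for matchings, which are the independent sets of line graphs. Kurita {\em et al.}~\cite{KuWaUnAr21} listed the independent sets of a graph with amortized delay proportional to its clique number. The ideals of a poset are the models of a conjunction of implications. Pruesse and Ruskey~\cite{PrRu93} listed them with delay $O(n)$, and Brenner and Fink~\cite{BrFi26} have now reached constant amortized delay for both ideals and antichains, with at most three changes between consecutive solutions.

Fast matrix multiplication is a classical tool for cliques of fixed size~\cite{NePo85}. It also speeds up the listing of maximal cliques, where it gives delays above $n^2$~\cite{CoRi18,MaUn04}. The work closest to ours is that of Dalirrooyfard {\em et al.}~\cite{DaMaVaXu24}, who extended the triangle listing algorithms of~\cite{BjPaVaZw14} and studied how to list cliques from smaller cliques. Write $N_k$ for the number of $k$-cliques. If the matrix multiplication exponent is $2$, and if $N_{k+1}$ is large enough compared with $N_k$, they obtain the $(k+1)$-cliques from the $k$-cliques in time $\tilde{O}\bigl(N_k^{2/k}N_{k+1}^{1-2/(k+1)}\bigr)$.

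For arbitrary graphs or formulas, we know of no earlier algorithm with delay $O(n^{1-\eta})$ for some $\eta>0$, even in the amortized sense. We prove that every positive exponent can be achieved.

\begin{mainresult}
For every $\eps>0$, a deterministic algorithm lists the models of any reduced 2-CNF formula on $n$ variables with worst-case delay $O(n^{\eps})$. Its preprocessing time and its space are polynomial in $n$, and consecutive models differ in at most three variables. In particular, the same holds for the cliques and for the independent sets of any $n$-vertex graph.
\end{mainresult}

``Reduced'' means that constant variables and copies of variables have been substituted away, which is no loss of generality (Section~\ref{subsec:formulas}). The result is theoretical, as the degree of the polynomial is doubly exponential in $1/\eps$. It determines the exponent of the delay, but it does not give constant delay.

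The heart of the proof is a statement on consecutive clique sizes. Once $k$ exceeds a constant depending on $\eps$, the $(k+1)$-cliques can be obtained from the $k$-cliques in time $n^{\eps}(N_k+N_{k+1})(k\log n)^{O(1)}$, whatever $N_k$ and $N_{k+1}$ are. A clique that shares $k-1$ of its vertices with few other cliques is easy to extend. When no such clique is left, an entropy argument shows that the remaining family is close to a union of large products. Matrix multiplication then extends many cliques at once.

Section~\ref{sec:preliminaries} fixes the notation and collects the tools. Section~\ref{sec:limits} explains why combinatorial methods should not be expected to give the result. In Section~\ref{sec:cliques}, we treat cliques, with an amortized bound and no restriction on the space. In Section~\ref{sec:models}, we pass to 2-CNF formulas, worst-case delay and polynomial space. Section~\ref{sec:conclusion} contains some open questions.

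\section{Preliminaries} \label{sec:preliminaries}

The facts gathered in this section are known or elementary. We include the short proofs.

\subsection{Graphs and enumeration}

We write $[n]=\set{1,\ldots,n}$ and assume $n\ge 2$. Graphs are simple, their vertices belong to $[n]$, and they are given by their adjacency matrix. The empty set counts as a clique. We denote by $\cK_k$ the family of cliques with $k$ vertices, and by $\Gamma(K)$ the set of vertices adjacent to all vertices of $K$. Subsets of cliques are cliques, so a graph with $N$ cliques has no clique larger than $\log_2 N$.

A clique of $\cK_k$ is stored as an increasing tuple $K=(v_1,\ldots,v_k)$. For a set of positions $S\subseteq [k]$, the subtuple $K_S=(v_i)_{i\in S}$ is the \textit{$S$-part} of $K$. Unions of sets of positions are written by juxtaposition: $ZA$ stands for $Z\cup A$.

Our algorithms are deterministic and run on a word RAM with words of logarithmic length. Tuples are grouped and looked up with balanced search trees. Constants in $O(\cdot)$ may depend on $\eps$. In Section~\ref{sec:cliques}, $O^*(\cdot)$ also hides a polynomial in $k$ and $\log n$. In Section~\ref{sec:models}, it hides a polynomial in $\log n$.

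As is usual for sublinear delay, an enumeration algorithm keeps the current solution in an array of $n$ bits. It modifies this array and \textit{announces} each solution exactly once. The \textit{preprocessing} is the time before the first announcement. The \textit{delay} is the maximum time from an announcement to the next one, or to the end of the execution.

\subsection{2-CNF formulas and event structures} \label{subsec:formulas}

A 2-CNF formula is \textit{reduced} if it is satisfiable, no variable has the same value in all models, and no two variables are equal in all models or opposite in all models. We also discard repeated clauses. As 2-SAT is solvable in linear time~\cite{AsPlTa79}, any satisfiable formula can be reduced in polynomial time by substitutions. The value of an eliminated variable is then read in constant time from its representative. The formula describing the cliques of a graph is already reduced, since the empty set and the singletons are cliques.

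An \textit{event structure}~\cite{NiPlWi81} is a poset, with order $\preceq$, together with a symmetric and irreflexive \textit{conflict} relation $\#$ such that $x\,\#\,y$ and $y\preceq z$ imply $x\,\#\,z$. A \textit{configuration} is a down-closed set with no two elements in conflict.

\begin{lemma}[Models and configurations~\cite{BaCo93,Fe94}]
Given a reduced 2-CNF formula, one can negate some variables and compute an event structure on the variables, in polynomial time, so that the models are exactly the characteristic vectors of the configurations.
\label{le:models}
\end{lemma}
\begin{proof}
Find a model and negate variables so that it becomes the zero vector. We identify an assignment with its set of true variables. Put $x\preceq y$ if all models containing $y$ contain $x$, and $x\,\#\,y$ if no model contains both. These relations are computed with $O(n^2)$ satisfiability tests. They form an event structure because the formula is reduced, and every model is a configuration. Conversely, each clause has a negative literal and none forces a variable. Unless it is a tautology, it reads $\neg y\vee x$, and then $x\preceq y$, or $\neg x\vee\neg y$, and then $x\,\#\,y$. So it holds in every configuration.
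\end{proof}

We number the elements by $[n]$ in such a way that $x\prec y$ implies $x<y$. The words \textit{largest} and \textit{maximal} refer to $<$ and to $\prec$ respectively. We write $\down y=\set{x : x\preceq y}$. Two elements are \textit{orthogonal}, written $x\perp y$, if they are incomparable and not in conflict. This relation defines the \textit{orthogonality graph} $G$.

Any $U\subseteq [n]$ induces an event structure. We denote its set of configurations by $\cF(U)$ and put $\nu(U)=\card{\cF(U)}$.

\begin{lemma}[Configurations and cliques]
The map sending $F$ to its set $\max(F)$ of maximal elements is a bijection from $\cF(U)$ to the cliques of $G[U]$. Moreover, each element of $U$ has at most $\log_2\nu(U)$ lower covers in $U$.
\label{le:bijection}
\end{lemma}
\begin{proof}
The set $\max(F)$ is a clique, and $F$ is its down-closure in $U$. Conversely, let $K$ be a clique. A conflict between $x\preceq u$ and $y\preceq v$, with $u,v\in K$, would give $u\,\#\,v$. So the down-closure of $K$ in $U$ is a configuration, and its maximal elements are those of $K$. Finally, the lower covers of $y$ are the maximal elements of the configuration $(\down y\cap U)\setminus\set{y}$, hence they form a clique.
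\end{proof}

Configurations are the vertices of a median graph~\cite{BaCo93}. In that language, Lemma~\ref{le:bijection} is the bijection between vertices and pairwise orthogonal families of $\Theta$-classes, which Berg\'e and Habib~\cite{BeHa21} use to compute eccentricities. Here it gives each configuration a name made of at most $\log_2\nu(U)$ elements.

\subsection{Entropy and matrix products}

We denote entropy by $H$ and mutual information by $I$, both with natural logarithms. Recall that $I(X;Y\mid Z)=H(X\mid Z)-H(X\mid Y,Z)\ge 0$. Besides this inequality, we only need the chain rule and the bound $H(X)\le\ln n$ for $X\in[n]$; see~\cite{CoTh06}.

Let $\cU\subseteq [n]^k$ be a nonempty family of tuples. For $K\in\cU$ and $S\subseteq[k]$, the \textit{degree} $d_S(K)$ is the number of tuples of $\cU$ having the same $S$-part as $K$.

\begin{lemma}[From information to degrees]
Let $Z,S,T\subseteq[k]$ be disjoint, let $K$ be uniform in $\cU$, and let $\iota=I(K_S;K_T\mid K_Z)$. With probability at least $7/8$,
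\[
d_Z(K)\,d_{ZST}(K)\le e^{8(\iota+1)}\,d_{ZS}(K)\,d_{ZT}(K).
\]
\label{le:pointwise}
\end{lemma}
\begin{proof}
Let $\rho=d_Zd_{ZST}/(d_{ZS}d_{ZT})$. By definition, $\Ex[\ln\rho]=\iota$. The mean of $1/\rho$ is the sum of $d_{ZS}d_{ZT}/(\card{\cU}d_Z)$ over the distinct $ZST$-parts occurring in $\cU$. The terms with a given $Z$-part add up to at most $d_Z/\card{\cU}$, so $\Ex[1/\rho]\le 1$. The variable $\ln\rho+1/\rho$ is positive, larger than $\ln\rho$, and has mean at most $\iota+1$. Markov's inequality gives the result.
\end{proof}

Our only algebraic tool is Coppersmith's algorithm. Its implementation is detailed in~\cite{Wi14}.

\begin{lemma}[Rectangular products~\cite{Co82,Wi14}]
The product over the integers of an $m\times\lfloor m^{1/10}\rfloor$ matrix and an $\lfloor m^{1/10}\rfloor\times m$ matrix with entries in $\set{0,1}$ can be computed deterministically in time $m^2(\log m)^{O(1)}$.
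\label{le:coppersmith}
\end{lemma}

\section{Limits of combinatorial algorithms} \label{sec:limits}

The constant-delay algorithms mentioned in the introduction rely on branching and amortization. We first observe that such methods meet a known barrier on general graphs. The \textit{combinatorial $k$-clique hypothesis}~\cite{AbBaVa18} asserts that, for all $k\ge3$ and $\eta>0$, no combinatorial algorithm detects a $k$-clique in time $O(n^{k-\eta})$. The word ``combinatorial'' is informal and excludes fast matrix multiplication.

\begin{theorem}
Let $0<\eta\le 1$. Suppose that an algorithm lists the $N$ cliques of any $n$-vertex graph in total time $O(n^c+n^{1-\eta}N)$. Then, for every fixed integer $k\ge c+1$, one truncated run of this algorithm detects a $k$-clique in time $O(n^{k-\eta})$.
\label{th:limits}
\end{theorem}
\begin{proof}
A graph without $k$-cliques has $N=O(n^{k-1})$ cliques, so on such a graph the algorithm stops within $O(n^{k-\eta})$ steps. Run it for that many steps, keeping track of the size of the current solution. The graph has a $k$-clique if and only if one is announced or the run is unfinished.
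\end{proof}

Under the hypothesis, the exponent in Feder's bound is therefore optimal among combinatorial algorithms, whatever the degree of the preprocessing. The proof also locates the difficulty: we must certify, for many cliques at once, that they have few common neighbors.

\section{Listing cliques in amortized time $n^{\eps}$} \label{sec:cliques}

The proof has two parts. Section~\ref{subsec:frames} is a structural statement on families of tuples and involves no graph. Section~\ref{subsec:counting} turns it into an algorithm which counts, and then lists, the common neighbors of all $k$-cliques.

We fix $0<\eps\le1$ and the following parameters:
\[
D=\lceil n^{\eps}\rceil,\qquad q=\lceil 640/\eps\rceil,\qquad \lambda=3000>e^8 .
\]
We also define $s_0=1$, $s_{i+1}=2qs_i(qs_i+1)$, and $t=s_q$. The constant $t$ depends only on $\eps$. From $4q^2s_{i+1}\le(4q^2s_i)^2$, we get $4\le t\le(4q^2)^{2^q}$. The choice of $q$ ensures that
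\begin{equation}
n^{32/q}\le D^{1/20}.
\label{eq:q}
\end{equation}
Throughout this section, $k\ge t$.

\subsection{Frames of thick families} \label{subsec:frames}

\textbf{Frames.} We divide the positions of a tuple into four sets. In the algorithm, the $Z$-part will be fixed. The $A$-parts and the $B$-parts will index the rows and the columns of a matrix product, and the $C$-parts will be summed over.

\begin{definition}[Frame]
A {\em frame} is a partition $(Z,A,B,C)$ of $[k]$ such that $A\cup B\cup C\subseteq[t]$ and $\card{A}=\card{B}\ge q$. Its {\em width} is $a=\card{A}$.
\end{definition}

There are at most $4^t$ frames. We look for one with two properties. Rows and columns should be almost independent, so that few entries of the product are wasted. Together they should also say little about the $C$-part, compared with the width, so that the inner dimension of the product is small. The proof below combines the pigeonhole argument of correlation rounding~\cite{RaTa12} with a separation of scales, as in the strong regularity lemma~\cite{AlFiKrSz00}.

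\begin{theorem}
For every random vector $Y\in[n]^k$, there is a frame, of some width $a$, such that
\[
I(Y_A;Y_B\mid Y_Z)\le\frac{4}{q}\ln n
\qquad\text{and}\qquad
I(Y_{AB};Y_C\mid Y_Z)\le\frac{4a}{q}\ln n .
\]
\label{th:entropy}
\end{theorem}
\begin{proof}
In this proof, we divide all entropies by $\ln n$. For $1\le j\le t$, let $g(j)$ be the average of $H(Y_i\mid Y_{[k]\setminus S})$ over all pairs $(i,S)$ with $i\in S\subseteq[t]$ and $\card{S}=j$. Conditioning does not increase entropy, so
\[
0\le g(1)\le\cdots\le g(t)\le1 .
\]
Hence $g(s_{i+1})-g(s_i)\le1/q$ for some $0\le i<q$. Put $s=s_i$ and $a=qs$, so that $s_{i+1}=2a(a+1)$. The $a$ differences $g(c+2a)-g(c)$, for $c=2a,4a,\ldots,2a^2$, add up to $g(s_{i+1})-g(2a)\le1/q$. We can thus fix one of these values $c$ with
\[
g(c+2a)-g(c)\le\frac{1}{qa}
\qquad\text{and}\qquad
g(c+2a)-g(s)\le\frac1q .
\]
As $c+2a\le t$, we can draw a frame with $\card{A}=\card{B}=a$ and $\card{C}=c$ uniformly at random. Revealing the coordinates one by one in a random order, the chain rule gives
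\begin{align*}
\Ex\,H(Y_A\mid Y_Z)&=\sum_{j=c+a+1}^{c+2a}g(j)\le a\,g(c+2a),
&\Ex\,H(Y_A\mid Y_{ZB})&=\sum_{j=c+1}^{c+a}g(j)\ge a\,g(c),\\
\Ex\,H(Y_{AB}\mid Y_Z)&=\sum_{j=c+1}^{c+2a}g(j)\le 2a\,g(c+2a),
&\Ex\,H(Y_{AB}\mid Y_{ZC})&=\sum_{j=1}^{2a}g(j)\ge 2a\,g(s)-s .
\end{align*}
Let $I_1$ and $I_2$ be the two mutual informations of the statement. The first line yields $\Ex\,I_1\le1/q$, and the second one yields $\Ex\,I_2\le2a/q+s=3a/q$. Some frame therefore satisfies $I_1+I_2/a\le4/q$. Both terms are nonnegative, which ends the proof.
\end{proof}

\textbf{Thick families.} Lemma~\ref{le:coppersmith} only helps when there are many rows and columns. The following condition guarantees it.

\begin{definition}[Lines and thickness]
Let $\cU\subseteq[n]^k$ and $i\in[k]$. The {\em lines} of $\cU$ in direction $i$ are the classes of tuples of $\cU$ which agree outside position $i$. A nonempty family is {\em thick} if each of its lines, in each direction, has at least $D$ members.
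\end{definition}

\begin{definition}[Good tuples]
Consider a frame of width $a$ and put $m=D^a$. A tuple of $\cU$ is {\em good} for this frame if its degrees satisfy:
\begin{enumerate}
\item[(i)] $d_Z\,d_{ZAB}\le\lambda D\,d_{ZA}\,d_{ZB}$,
\item[(ii)] $d_Z\le\lambda m^{1/20}\,d_{ZAB}\,d_{ZC}$,
\item[(iii)] $m\,d_{ZA}\le8d_Z$ and $m\,d_{ZB}\le8d_Z$.
\end{enumerate}
\label{def:good}
\end{definition}

\begin{theorem}
Every thick family $\cU\subseteq[n]^k$ has a frame for which at least half of its tuples are good.
\label{th:good}
\end{theorem}
\begin{proof}
Take the frame given by Theorem~\ref{th:entropy} for a uniform tuple of $\cU$. We show that each of the four inequalities fails for at most one eighth of the tuples.

For (i), apply Lemma~\ref{le:pointwise} with $S=A$ and $T=B$. By~\eqref{eq:q}, the factor $e^{8(\iota+1)}$ is at most $e^8n^{32/q}\le\lambda D$. For (ii), apply it with $S=AB$ and $T=C$. Here $d_{ZABC}=1$, and the factor is at most $e^8n^{32a/q}\le\lambda m^{1/20}$.

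For (iii), call \textit{$S$-class} a class of tuples of $\cU$ which agree outside $S$. Every $S$-class has at least $D^{\card{S}}$ members, by induction on $\card{S}$. Indeed, for $i\in S$, it contains a line in direction $i$, and so it contains at least $D$ distinct $(S\setminus\set{i})$-classes. Now consider an $A$-class. It has at least $m$ members, with a common $Z$-part $z$ and pairwise distinct $A$-parts. The degrees $d_{ZA}$ of the $A$-parts occurring with $z$ in $\cU$ add up to $d_Z$, so at most $m/8$ of them exceed $8d_Z/m$. The first inequality of (iii) thus fails for at most one eighth of each $A$-class. The second one is symmetric.
\end{proof}

\subsection{Counting common neighbors} \label{subsec:counting}

For $J\subseteq[n]$ and $K\in\cK_k$, let $f_J(K)=\card{\Gamma(K)\cap J}$. We say that a family $\cS\subseteq\cK_k$ \textit{supports} $f_J$ if $f_J$ is zero on $\cK_k\setminus\cS$. We want to evaluate $f_J$ on a given supporting family. Three devices used below are borrowed from output-sensitive matrix multiplication, see~\cite{AbBrFiKu24}: isolating unknown values by hashing, subtracting the known ones, and finding the support recursively. Grouping tuples by their degrees is common in the evaluation of joins, see~\cite{AbHuSu25}.

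\textbf{One round on a thick family.} Here $\cU$ is the set of cliques whose value is still unknown. All degrees refer to $\cU$.

\begin{theorem}
Suppose we are given $J$, a family $\cS$ supporting $f_J$, a thick subfamily $\cU\subseteq\cS$, and the values of $f_J$ on $\cS\setminus\cU$. In time $O^*(D\card{\cS})$, we can compute $f_J$ on at least a quarter of $\cU$.
\label{th:round}
\end{theorem}
\begin{proof}
We compute the degrees for each frame by sorting, and we select a frame as in Theorem~\ref{th:good}. Let $a$ be its width and $m=D^a$. As $a\ge q$, Equation~\eqref{eq:q} gives $n\le m^{1/20}$.

We put two good tuples in the same \textit{group} if they have the same $Z$-part $z$ and the same powers of two $\delta_A,\delta_B,\delta$, where
\[
\delta_A\le d_{ZA}<2\delta_A,\qquad\delta_B\le d_{ZB}<2\delta_B,\qquad\delta\le d_{ZAB}<2\delta .
\]
Let $\cS_z$ and $\cU_z$ be the sets of tuples of $\cS$ and of $\cU$ with $Z$-part $z$. Each $z$ has $O^*(1)$ groups. It is thus enough to evaluate $f_J$ on half of a group $\cG$ in time $O^*(D\card{\cS_z})$.

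\textit{Sizes.} Let $d=\card{\cU_z}$. Let $\cA$, $\cB$, $\cC$ be the sets of $A$-parts, $B$-parts and $C$-parts of the tuples of $\cG$. Each element of $\cA$ occurs in at least $\delta_A$ tuples of $\cU_z$, so $\card{\cA}\le d/\delta_A$. With condition~(iii), we get $\card{\cA}+m\le9d/\delta_A$, and likewise $\card{\cB}+m\le9d/\delta_B$. Condition~(i) implies $d\delta\le4\lambda D\delta_A\delta_B$. Hence
\begin{equation}
(\card{\cA}+m)(\card{\cB}+m)\,\delta\le324\lambda Dd .
\label{eq:outer}
\end{equation}
By condition~(ii), each element of $\cC$ occurs in at least $d/(2\lambda m^{1/20}\delta)$ tuples of $\cU_z$. So $\card{\cC}\le2\lambda m^{1/20}\delta$, and
\begin{equation}
n\card{\cC}\le2\lambda m^{1/10}\delta .
\label{eq:inner}
\end{equation}

\textit{Isolation.} A \textit{rival pair} is an ordered pair $(K,K')$ of distinct tuples such that $K\in\cG$, $K'\in\cU_z$, $K'_{AB}=K_{AB}$ and $K'_C\in\cC$. Note that $K_C\neq K'_C$. There are at most $2\delta\card{\cG}$ rival pairs. Let $2^{\ell}=4\delta$. We build a map $h:\cC\to\set{0,1}^{\ell}$, one bit after the other. A rival pair \textit{survives} as long as its two $C$-parts have received the same bits.

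To add a bit, we scan $\cC$. The current element $\gamma$ receives a value which separates at least half of the surviving pairs between $\gamma$ and the elements scanned before. To find this value, we maintain two counters for each $AB$-part and each bit string. They count the tuples of $\cG$, respectively of $\cU_z$, which have this $AB$-part and whose $C$-part is already scanned and carries this string. Only nonzero counters are stored. Treating $\gamma$ takes $O(1)$ counter operations for each tuple of $\cU_z$ with $C$-part $\gamma$. So a scan takes time $O^*(d)$, and it at least halves the number of surviving pairs.

After $\ell$ scans, at most $\card{\cG}/2$ pairs survive. At least half of the tuples $K\in\cG$ are therefore \textit{isolated}, meaning that no pair $(K,K')$ survives.

\textit{Products.} A tuple indexed by a subset of $[k]$ is \textit{valid} if its entries are pairwise adjacent and increase with their positions. For each $w\in\set{0,1}^{\ell}$, we define a $0/1$ matrix $P_w$. Its rows are indexed by $\cA$ and its columns by $h^{-1}(w)\times J$. We set $P_w[\alpha,(\gamma,x)]=1$ if the tuple $(z,\alpha,\gamma)$ is valid and $x$ is adjacent to all its entries. We define $Q_w[(\gamma,x),\beta]$ in the same way from $(z,\beta,\gamma)$, for $\beta\in\cB$.

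Let $K\in\cG$, $\alpha=K_A$ and $\beta=K_B$. Validity is a condition on pairs of positions, and $(z,\alpha,\beta)$ is valid. So $P_w[\alpha,(\gamma,x)]\,Q_w[(\gamma,x),\beta]=1$ exactly when $(z,\alpha,\beta,\gamma)$ is a clique of $\cK_k$ with common neighbor $x$. It follows that
\[
(P_wQ_w)[\alpha,\beta]=\sum_{\substack{K'\in\cK_k,\ K'_{ZAB}=K_{ZAB}\\ K'_C\in h^{-1}(w)}}f_J(K').
\]
Suppose that $K$ is isolated and take $w=h(K_C)$. The terms with $K'\notin\cS$ are zero. Those with $K'\in\cS\setminus\cU$ are known. The only term with $K'\in\cU$ is $f_J(K)$. One pass over $\cS_z\setminus\cU$ subtracts all known terms from the products, and we then read the value of every isolated tuple.

\textit{Time.} We cut each $P_w$ into submatrices of size $m\times\lfloor m^{1/10}\rfloor$, and each $Q_w$ accordingly, padding with zeros. By~\eqref{eq:inner}, the number of products of submatrices is at most
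\[
\left\lceil\frac{\card{\cA}}{m}\right\rceil\left\lceil\frac{\card{\cB}}{m}\right\rceil\sum_{w\in\set{0,1}^{\ell}}\left(1+\frac{n\card{h^{-1}(w)}}{\lfloor m^{1/10}\rfloor}\right)
=O\left(\frac{(\card{\cA}+m)(\card{\cB}+m)\,\delta}{m^2}\right).
\]
By Lemma~\ref{le:coppersmith}, each of them costs $O^*(m^2)$, which also covers writing the factors and adding up the results. By~\eqref{eq:outer}, the total is $O^*(Dd)$. The other steps take time $O^*(\card{\cS_z})$, and $d\le\card{\cS_z}$.
\end{proof}

\textbf{Short lines.} A family which is not thick has a line with fewer than $D$ members. We evaluate such a line directly. Algorithm~\ref{algo:count} alternates between the two operations. We denote by $\cK_k^J$ the family of $k$-cliques which meet $J$.

\begin{algorithm}[t]
\DontPrintSemicolon
\KwIn{a set $J$, a family $\cS$ supporting $f_J$, the family $\cK_k^J$}
\KwOut{$f_J(K)$ for all $K\in\cS$}
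\lForAll{$K\in\cK_k^J$ and $x\in K\cap J$}{append $x$ to the list of $K\setminus\set{x}$}
$\cU\leftarrow\cS$\;
\While{$\cU\neq\emptyset$}{
  \eIf{$\cU$ has a line with fewer than $D$ members}{
    let $i$ be its direction and $L$ the $(k-1)$-clique common to its members\;
    \ForAll{$K=(v_1,\ldots,v_k)$ in this line}{
      $f_J(K)\leftarrow$ number of neighbors of $v_i$ in the list of $L$\;
      remove $K$ from $\cU$\;
    }
  }{
    apply Theorem~\ref{th:round} and remove the evaluated cliques from $\cU$\;
  }
}
\caption{Evaluation of $f_J$ on a supporting family}
\label{algo:count}
\end{algorithm}

\begin{theorem}
Algorithm~\ref{algo:count} evaluates $f_J$ on $\cS$ in time $O^*\bigl(D(\card{\cS}+|\cK_k^J|)\bigr)$.
\label{th:count}
\end{theorem}
\begin{proof}
After the first line, the list of a $(k-1)$-clique $L$ is $\Gamma(L)\cap J$, where empty lists are not stored. For $K=L\cup\set{v_i}$, the set $\Gamma(K)\cap J$ consists of the neighbors of $v_i$ in this list. So the first branch is correct. The second branch is correct because $\cU$ is thick when it is taken.

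The lists have total length at most $k|\cK_k^J|$. Tuples never return to $\cU$, so each pair $(i,L)$ is treated at most once. Each list is thus scanned at most $kD$ times. Maintaining the lines and their sizes costs $O^*(1)$ per tuple of $\cS$. The second branch removes at least a quarter of $\cU$, so it is taken $O(\log\card{\cS})=O(k\log n)$ times, at cost $O^*(D\card{\cS})$ each.
\end{proof}

\textbf{From counting to listing.} We now locate the common neighbors by bisection.

\begin{theorem}
For every $k\ge t$, the family $\cK_{k+1}$ can be computed from $\cK_k$ in time $O^*\bigl(n^{\eps}(\card{\cK_k}+\card{\cK_{k+1}})\bigr)$.
\label{th:next_level}
\end{theorem}
\begin{proof}
Halving $[n]$ repeatedly gives a binary tree of intervals, of depth $O(\log n)$. We explore it from the root. At an interval $J$, we run Algorithm~\ref{algo:count} with a family $\cS_J$, defined as follows. At the root, $\cS_{[n]}=\cK_k$. If $J'$ is a child of $J$, then $\cS_{J'}=\set{K\in\cS_J : f_J(K)>0}$. This family supports $f_{J'}$, and we skip $J'$ if it is empty. We obtain $\cK_k^{J'}$ by filtering $\cK_k^J$.

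The intervals of a given depth are disjoint. So their families $\cK_k^J$ have total size at most $k\card{\cK_k}$. Below the root, their families $\cS_J$ have total size at most
\[
2\sum_{K\in\cK_k}\card{\Gamma(K)}=2(k+1)\card{\cK_{k+1}} .
\]
The running time follows from Theorem~\ref{th:count}. The leaves reveal all pairs $(K,x)$ with $x\in\Gamma(K)$. Those in which $x$ is larger than all vertices of $K$ give each clique of $\cK_{k+1}$ once.
\end{proof}

\begin{corollary}
The $N$ cliques of a graph can be listed in time $O(n^t)+n^{\eps}N(\log nN)^{O(1)}$.
\label{co:all_cliques}
\end{corollary}
\begin{proof}
We find the cliques with at most $t$ vertices by exhaustive search. Then we apply Theorem~\ref{th:next_level} for $k=t,t+1,\ldots$ as long as $\cK_k$ is nonempty, which forces $k\le\log_2N$.
\end{proof}

Stopping at a given size, we obtain the same bound for any skeleton of the clique complex, with $N$ the number of faces of this skeleton.

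\section{Listing all models with delay $O(n^{\eps})$} \label{sec:models}

By Lemma~\ref{le:models}, we have to list the configurations of an event structure on $[n]$. Corollary~\ref{co:all_cliques} and Lemma~\ref{le:bijection} give their names, but in no useful order and with possibly exponential space. We first cut the set of configurations into blocks of polynomial size and link them into one spanning tree (Section~\ref{subsec:pieces}). We then traverse this tree, building the blocks on the way (Section~\ref{subsec:traversal}). We put $M=n^{t+1}$.

\subsection{Pieces and blocks} \label{subsec:pieces}

For $U\subseteq[n]$, $0\le i\le n$ and $j\in U$, we define
\[
U_i=U\cap[i]\qquad\text{and}\qquad U^j=\set{x\in U : x<j,\ x\perp j}.
\]
The set $U_i$ is down-closed in $U$. So $\cF(U_i)$ consists of the configurations of $\cF(U)$ contained in $[i]$.

\begin{lemma}
Let $j\in U$. The configurations of $\cF(U)$ with largest element $j$ are exactly the sets $(\down j\cap U)\cup F'$ with $F'\in\cF(U^j)$. Moreover, $\nu(U_{i-1})\le\nu(U_i)\le2\nu(U_{i-1})$ for all $i\in[n]$.
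\label{le:largest}
\end{lemma}
\begin{proof}
Let $F\in\cF(U)$ have largest element $j$. It contains $\down j\cap U$. Its other elements are smaller than $j$, incomparable with $j$ and not in conflict with $j$. They form the set $F\cap U^j$, which belongs to $\cF(U^j)$.

Conversely, let $F'\in\cF(U^j)$. There is no conflict inside $\down j$, and a conflict between $x\in F'$ and $y\preceq j$ would give $x\,\#\,j$. So the union is conflict-free. To see that it is down-closed, let $y\in U\setminus\down j$ with $y\prec x\in F'$. Then $y<x<j$, and $y\,\#\,j$ would give $x\,\#\,j$. Hence $y\in U^j$, and so $y\in F'$.

Finally, $\nu(U_i)$ is the number of cliques of $G[U_i]$. Adding a vertex to a graph keeps all its cliques and at most doubles their number.
\end{proof}

\begin{definition}[Pieces]
A {\em piece} is a pair $(R,U)$ of disjoint subsets of $[n]$. Its {\em members} are the sets $R\cup F$ with $F\in\cF(U)$, and its {\em root} is the member $R$. Let $i\le n$ be the largest integer with $\nu(U_i)\le M$.
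\begin{itemize}
\item The {\em block} of the piece is the set of members $R\cup F$ with $F\in\cF(U_i)$.
\item For each $j\in U$ with $j>i$, it has a {\em subpiece} $\bigl(R\cup(\down j\cap U),\,U^j\bigr)$. The {\em anchor} of this subpiece is its root deprived of $j$.
\end{itemize}
\label{def:pieces}
\end{definition}

By Lemma~\ref{le:largest}, the block and the subpieces partition the members of a piece, and a piece which has subpieces has a block of size more than $M/2$. The anchor of a subpiece is a member of the piece, because $(\down j\cap U)\setminus\set{j}\in\cF(U)$.

From now on, we only consider the \textit{initial piece} $(\emptyset,[n])$ and the pieces obtained from it by taking subpieces repeatedly. This process ends since $\card{U^j}<\card{U}$. The blocks of these pieces partition the set of all configurations.

We give a \textit{parent} to each nonempty configuration. Write it as $R\cup F$, where $(R,U)$ is the piece whose block contains it and $F\in\cF(U)$. If $F\neq\emptyset$, the parent is obtained by deleting the largest element of $F$, and it lies in the same block. If $F=\emptyset$, the parent is the anchor of the piece. In both cases exactly one element is deleted. We thus obtain a tree $T$ on all configurations, with root $\emptyset$ and depth at most $n$.

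\begin{lemma}
All members of a piece lie in the subtree of $T$ rooted at the root of this piece.
\label{le:subtree}
\end{lemma}
\begin{proof}
It suffices to show that the parent of a member other than the root is again a member. This is clear in the block. The parent of the root of a subpiece is its anchor. The other members of a subpiece have their parent in that subpiece, by induction on $\card{U}$.
\end{proof}

We store a member $R\cup F$ of a block under the name $\max(F)$, which has at most $\log_2M=O(\log n)$ elements.

\begin{lemma}
Given a piece whose block has $b$ members, we can compute in time $O^*(n^t+n^{\eps}b)$ its subpieces, its block, and the edges of $T$ inside the block, each labeled with the deleted element.
\label{le:open}
\end{lemma}
\begin{proof}
To test whether $\nu(U_i)\le M$, we run the algorithm of Corollary~\ref{co:all_cliques} on $G[U_i]$, and we interrupt it if it exceeds its time bound for $N=M$. A test costs $O^*(n^t+n^{\eps}\min\set{\nu(U),M})$, and this minimum is at most $2b$. A binary search finds the integer $i$ of Definition~\ref{def:pieces} with $O(\log n)$ tests. It also provides the cliques of $G[U_i]$, which are the names of the members of the block. The subpieces and the lower covers in $U_i$ are computed in time $O(n^3)$.

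Let $K=\max(F)$ be nonempty and let $y$ be the largest element of $F$, which is also the largest element of $K$. The name of the parent is
\[
(K\setminus\set{y})\cup\set{x : x\text{ is a lower cover of }y\text{ in }U_i\text{, and }x\not\preceq v\text{ for all }v\in K\setminus\set{y}}.
\]
By Lemma~\ref{le:bijection}, $y$ has $O(\log n)$ lower covers in $U_i$. So this name is computed and looked up in time $O^*(1)$.
\end{proof}

\subsection{Traversal and delay} \label{subsec:traversal}

\textbf{The search.} We perform a depth-first search of $T$. A \textit{move} is the traversal of an edge, in either direction. We maintain a waiting list of pieces. When the search first reaches the root of a piece, it \textit{opens} this piece in three steps.
\begin{enumerate}
\item It builds the block and the subpieces with Lemma~\ref{le:open}.
\item It adds the subpieces to the waiting list.
\item For each waiting piece whose anchor lies in the new block, it removes this piece from the list and records its root as a child of the anchor.
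\end{enumerate}
The search starts by opening the initial piece.

\begin{theorem}
This procedure traverses all of $T$ in polynomial space. There is an integer $\tau=O^*(n^{\eps})$ such that any period of the execution containing $s$ moves has length at most $\tau(s+n^{t+3})$.
\label{th:search}
\end{theorem}
\begin{proof}
\textit{Correctness.} We check that, once a piece is opened, all children of the members of its block are known. For children in the same block, this is step~1. Any other child is the root of a subpiece $\Pi'$ of some piece $\Pi$. The anchor of $\Pi'$ is a member of $\Pi$. So it lies in the block of a piece $\Pi''$ which is $\Pi$ itself or is obtained from $\Pi$ by taking subpieces. Hence $\Pi'$ enters the waiting list before step~3 of the opening of $\Pi''$, and this step records it.

\textit{Space.} A piece is \textit{active} from the start of its opening until the search leaves the subtree of its root. The roots of the active pieces are distinct and lie on the path from $\emptyset$ to the current configuration. So at most $n+1$ pieces are active, and we keep their blocks and subpieces on a stack. If a subpiece of $\Pi$ has been created but not yet opened, then $\Pi$ is still active, by Lemma~\ref{le:subtree}. There are thus at most $n(n+1)$ such subpieces at any time. The space is polynomial.

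\textit{Time.} With the notation of Definition~\ref{def:pieces}, a configuration $X$ lies in the block of $(R,U)$ if and only if $R\subseteq X\subseteq R\cup U_i$. Its name is then found in time $O(n^2)$. So step~3 costs $O(n^4)$, and a whole opening fits in the bound of Lemma~\ref{le:open}. Apart from the openings, a move takes constant time.

Consider a period containing $s$ moves. Let $p$ be the number of pieces whose opening overlaps this period, and let $b$ be the total size of their blocks. If such a piece is no longer active at the end of the period, then its whole block was visited during the period. Therefore
\[
b\le s+1+(n+1)M .
\]
At most $2b/M$ of the $p$ pieces have subpieces, and each has at most $n$ of them. Each of the $p$ pieces is one of these subpieces, or was being opened when the period began, or was then created but not yet opened. Therefore
\[
p\le 2nb/M+1+n(n+1).
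\]
As $M=n^{t+1}$, the length of the period is $O^*(s+n^tp+n^{\eps}b)=O^*(n^{\eps}s+n^{t+3})$.
\end{proof}

\textbf{Regular output.} We finish with two standard techniques, an output queue and announcements at alternate depths; see Uno~\cite{Un03}.

\begin{theorem}
The models of a reduced 2-CNF formula can be listed with delay $O^*(n^{\eps})$, polynomial preprocessing and polynomial space, in such a way that consecutive models differ in at most three variables.
\label{th:delay}
\end{theorem}
\begin{proof}
The search writes its moves into a queue of capacity $\kappa=n^{t+3}$. A move is encoded by the element which is added or deleted. During the preprocessing, we apply Lemma~\ref{le:models} and run the search until the queue is full or the search is over. Then we repeat the following round. We take one move from the queue and apply it to the output array. After that, we run the search for $2\tau$ steps, stopping earlier if the queue becomes full or the search ends.

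Suppose that a round finds the queue empty although the search is not over. Let $u$ be the number of rounds since the queue was last full. During these rounds, the search ran for $2\tau u$ steps and made $u-\kappa$ moves. Theorem~\ref{th:search} gives $2\tau u\le\tau u$, a contradiction. So the moves are applied to the output array at intervals of $O(\tau)$.

We first announce the root of $T$. Then, for each move from an odd depth to an even depth, we announce its deeper endpoint. This is done just after the move if it goes down, and just before if it goes up. Each edge of $T$ is traversed once in each direction, so each configuration is announced exactly once. Every second move carries an announcement. Consecutive announcements are thus at most three moves apart.
\end{proof}

Applying Theorem~\ref{th:delay} with $\eps/2$ in place of $\eps$ absorbs the logarithmic factors and proves the main result.

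\section{Conclusion} \label{sec:conclusion}

We have shown that cliques, independent sets and models of 2-CNF formulas can be listed with delay $O(n^{\eps})$ for every $\eps>0$. With polynomial preprocessing, the infimum of the achievable exponents is therefore $0$. For combinatorial algorithms it is $1$, unless the combinatorial $k$-clique hypothesis fails.

Theorem~\ref{th:good} holds for arbitrary families of tuples, and the products of Theorem~\ref{th:round} only require that the constraints bear on pairs of positions. These two tools may thus apply to other problems with binary constraints.

Two questions remain open. The first one is whether the degree of the preprocessing can be made polynomial in $1/\eps$. Our doubly exponential bound comes from the sequence of scales in Theorem~\ref{th:entropy}. The second one is whether a single polynomial preprocessing allows polylogarithmic or constant delay, as it does for posets in the amortized sense. By Theorem~\ref{th:limits}, such an algorithm would have to detect cliques polynomially faster than exhaustive search.

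\begin{thebibliography}{99}

\bibitem{AbBaVa18}
A.~Abboud, A.~Backurs, and V.~Vassilevska~Williams.
\newblock If the current clique algorithms are optimal, so is {V}aliant's parser.
\newblock {\em SIAM J. Comput.}, 47(6):2527--2555, 2018.

\bibitem{AbBrFiKu24}
A.~Abboud, K.~Bringmann, N.~Fischer, and M.~K\"unnemann.
\newblock The time complexity of fully sparse matrix multiplication.
\newblock In {\em Proc. of SODA}, 2024.

\bibitem{AbHuSu25}
M.~Abo~Khamis, X.~Hu, and D.~Suciu.
\newblock Fast matrix multiplication meets the submodular width.
\newblock In {\em Proc. of PODS}, 2025.

\bibitem{AlFiKrSz00}
N.~Alon, E.~Fischer, M.~Krivelevich, and M.~Szegedy.
\newblock Efficient testing of large graphs.
\newblock {\em Combinatorica}, 20(4):451--476, 2000.

\bibitem{AsPlTa79}
B.~Aspvall, M.~F. Plass, and R.~E. Tarjan.
\newblock A linear-time algorithm for testing the truth of certain quantified {B}oolean formulas.
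\newblock {\em Inf. Process. Lett.}, 8(3):121--123, 1979.

\bibitem{BaCo93}
J.-P. Barth\'elemy and J.~Constantin.
\newblock Median graphs, parallelism and posets.
\newblock {\em Discret. Math.}, 111(1-3):49--63, 1993.

\bibitem{BeHa21}
P.~Berg\'e and M.~Habib.
\newblock Diameter, radius and all eccentricities in linear time for constant-dimension median graphs.
\newblock arXiv preprint, 2021. Extended abstract at LAGOS 2021.

\bibitem{BjPaVaZw14}
A.~Bj\"orklund, R.~Pagh, V.~Vassilevska~Williams, and U.~Zwick.
\newblock Listing triangles.
\newblock In {\em Proc. of ICALP}, 2014.

\bibitem{BrFi26}
S.~Brenner and J.~Fink.
\newblock Work on listing the ideals and antichains of posets, 2026.
\newblock Result quoted from~\cite{CaHeMuVe26}.

\bibitem{CaHeMuVe26}
J.~Cardinal, P.~Herkenrath, T.~M\"utze, and F.~Verciani.
\newblock A simple algorithm for computing {H}amilton paths on independent set polytopes.
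\newblock arXiv:2609.07304, 2026.

\bibitem{CoRi18}
C.~Comin and R.~Rizzi.
\newblock An improved upper bound on maximal clique listing via rectangular fast matrix multiplication.
\newblock {\em Algorithmica}, 80(12):3525--3562, 2018.

\bibitem{Co82}
D.~Coppersmith.
\newblock Rapid multiplication of rectangular matrices.
\newblock {\em SIAM J. Comput.}, 11(3):467--471, 1982.

\bibitem{CoTh06}
T.~M. Cover and J.~A. Thomas.
\newblock {\em Elements of Information Theory}.
\newblock Wiley, second edition, 2006.

\bibitem{CrHe97}
N.~Creignou and J.-J. H\'ebrard.
\newblock On generating all solutions of generalized satisfiability problems.
\newblock {\em RAIRO Theor. Inform. Appl.}, 31(6):499--511, 1997.

\bibitem{DaMaVaXu24}
M.~Dalirrooyfard, S.~Mathialagan, V.~Vassilevska~Williams, and Y.~Xu.
\newblock Towards optimal output-sensitive clique listing or: Listing cliques from smaller cliques.
\newblock In {\em Proc. of STOC}, 2024. arXiv:2307.15871.

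\bibitem{Fe94}
T.~Feder.
\newblock Network flow and 2-satisfiability.
\newblock {\em Algorithmica}, 11(3):291--319, 1994.

\bibitem{KuWaUnAr21}
K.~Kurita, K.~Wasa, T.~Uno, and H.~Arimura.
\newblock A constant amortized time enumeration algorithm for independent sets in graphs with bounded clique number.
\newblock {\em Theor. Comput. Sci.}, 874:32--41, 2021. arXiv:1906.09680.

\bibitem{MaUn04}
K.~Makino and T.~Uno.
\newblock New algorithms for enumerating all maximal cliques.
\newblock In {\em Proc. of SWAT}, 2004.

\bibitem{NePo85}
J.~Ne\v{s}et\v{r}il and S.~Poljak.
\newblock On the complexity of the subgraph problem.
\newblock {\em Comment. Math. Univ. Carolin.}, 26(2):415--419, 1985.

\bibitem{NiPlWi81}
M.~Nielsen, G.~Plotkin, and G.~Winskel.
\newblock Petri nets, event structures and domains, part {I}.
\newblock {\em Theor. Comput. Sci.}, 13:85--108, 1981.

\bibitem{PrRu93}
G.~Pruesse and F.~Ruskey.
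\newblock Gray codes from antimatroids.
\newblock {\em Order}, 10:239--252, 1993.

\bibitem{RaTa12}
P.~Raghavendra and N.~Tan.
\newblock Approximating {CSP}s with global cardinality constraints using {SDP} hierarchies.
\newblock In {\em Proc. of SODA}, 2012.

\bibitem{Un03}
T.~Uno.
\newblock Two general methods to reduce delay and change of enumeration algorithms.
\newblock Technical report, National Institute of Informatics, 2003.

\bibitem{Un15}
T.~Uno.
\newblock Constant time enumeration by amortization.
\newblock In {\em Proc. of WADS}, 2015.

\bibitem{Wi14}
R.~Williams.
\newblock Nonuniform {ACC} circuit lower bounds.
\newblock {\em J. ACM}, 61(1):2:1--2:32, 2014.

\end{thebibliography}

\end{document}
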